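\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\fa}{\mathfrak a}
\newcommand{\dm}{\,d\mathfrak m}
\newcommand{\cL}{\mathcal L}
\newcommand{\tO}{\widetilde O}
\newcommand{\sumstar}{\sideset{}{^*}\sum}
\DeclareMathOperator*{\Res}{Res}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title[The second moment at special points]{An asymptotic formula for the second moment of $GL(3)\times GL(2)$ $L$-functions at special points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\phi$ be a fixed Hecke--Maass cusp form for $SL(3,\Z)$, and let $u_j$ run over the Hecke--Maass cusp forms for $SL(2,\Z)$. We prove an asymptotic formula, with a power saving in the error term, for the second moment of $L(u_j\times\phi,\frac12+it_j)$ over $t_j\le T$. Only upper bounds were known before. The main step is to show that the root numbers of this family do not correlate with Dirichlet polynomials of length up to $T^{2-\eta}$. The same method evaluates the first moment.
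\end{abstract}
\maketitle

\section{Introduction}
Fix a Hecke--Maass cusp form $\phi$ for $SL(3,\Z)$. At the special point $\frac12+it_j$ the conductor of $L(u_j\times\phi,s)$ drops from $t_j^6$ to $t_j^3$. Refining a large sieve inequality of Luo \cite{Luo1}, Young \cite{Y} proved that
\begin{equation}\label{eq:young}
\sum_{t_j\le T}|L(u_j\times\phi,\tfrac12+it_j)|^2\ll T^{2+\varepsilon}.
\end{equation}
Chandee and Li \cite{CL} extended this bound to $GL(4)$, and Qi \cite{Qi} obtained its analogue on intervals of length $\sqrt T$. More recently Qi and Qiao \cite{QQ} sharpened Luo's inequality, and L.~Li \cite{Li} gave an upper bound for $GL(d)\times GL(2)$ which contains the results of \cite{Y,CL,Qi}. Asymptotic formulas are available when $\phi$ is replaced by a form of smaller degree; see \cite{Luo3,Qi2}. Here we replace \eqref{eq:young} by an asymptotic formula.

The proofs of the upper bounds discard the root number, which is essentially $(t_j/\pi e)^{-6it_j}$. An asymptotic formula has to take it into account. The Kuznetsov formula turns the sum of these root numbers over $t_j\asymp T$ into
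\[
T\sum_{c\asymp T^2}\frac{S(1,1;c)}{c}\,e(2\sqrt c),
\]
and Weil's bound then gives only the trivial estimate $T^{2+\varepsilon}$. In the same way, the bounds of \cite{BF} for $\sum_{t_j\le T}X^{it_j}$ become trivial at $X=T^6$. Most of our work goes into passing this barrier.

\section{Notation}
Let $A(l,m)$ be the Fourier coefficients of $\phi$, normalized as in \cite{Go}, and let $\mu_1,\mu_2,\mu_3$ be its Langlands parameters. We have $A(l,m)\ll(lm)^{5/14+\varepsilon}$ and $|\Re\mu_i|\le\frac5{14}$ by the bounds of Kim and Sarnak (see \cite{BB}).

The form $u_j$ has Laplace eigenvalue $\frac14+t_j^2$, Hecke eigenvalues $\lambda_j(n)$, parity $\fa_j\in\{0,1\}$, and harmonic weight
\[
\alpha_j=\frac{|\rho_j(1)|^2}{\cosh\pi t_j}=\frac{2}{L(\mathrm{sym}^2u_j,1)}=t_j^{o(1)}.
\]
Fix a parity $\fa$. The letter $u$ denotes a form $u_j$ of parity $\fa$ or, if $\fa=0$, an Eisenstein series $E_t$. We write $t>0$ for its spectral parameter and $\lambda(n)$ for its Hecke eigenvalues, and we put
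\[
\int F\dm=\sum_{\fa_j=\fa}\alpha_jF(u_j)+\delta_{\fa=0}\,\frac2\pi\int_0^\infty\frac{F(E_t)}{|\zeta(1+2it)|^2}\,dt.
\]
Define
\[
\cL(s)=L(u\times\phi,\tfrac12+it+s)=\sum_{l,m\ge1}\frac{A(l,m)\lambda(m)}{(l^2m)^{\frac12+it+s}},\qquad
\Gamma_\fa(s)=\prod_{i=1}^3\Gamma_\R(\tfrac12+\fa+s+\mu_i).
\]
With $\widetilde f(s)=\overline{f(\bar s)}$, the functional equation is the following identity of entire functions:
\begin{equation}\label{eq:FE}
\Gamma_\fa(s)\Gamma_\fa(s+2it)\cL(s)=(-1)^\fa\,\widetilde\Gamma_\fa(-s)\widetilde\Gamma_\fa(-s-2it)\widetilde\cL(-s).
\end{equation}

For $\kappa\ge1$ let
\[
R_\kappa(s)=\sum_N\frac{r_\kappa(N)}{N^s}=\sum_{l^2m=l'^2n}\frac{A(l,m)\overline{A(l',n)}}{(l^2m)^s}\sum_{\substack{g\mid(m,n)\\ mn=g^2\kappa^2}}1,
\qquad R(s)=\frac{\zeta(2)}2\sum_{\kappa\ge1}\frac{R_\kappa(s)}\kappa.
\]
Then $R_1(s)=L(\phi\times\widetilde\phi,s)/\zeta(3s)$, whose only singularity in $\Re s\ge\frac45$ is a simple pole at $s=1$. The Euler factors of $R_\kappa$ and $R_1$ differ only at primes dividing $\kappa$. Also $r_\kappa(N)\ll N^{5/7+\varepsilon}$, and $r_\kappa(N)=0$ unless $\kappa\mid N$. Hence $R_\kappa/R_1$ is holomorphic in that half-plane, and
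\begin{equation}\label{eq:Rk}
R_\kappa(s)/R_1(s)\ll\kappa^{-1/20}\qquad(\Re s\ge\tfrac45).
\end{equation}
The series $R$ has nonnegative coefficients, because the kernel $\sum_{g\mid(m,n)}g/\sqrt{mn}$ is positive semidefinite. So the absolutely convergent Euler product $R/R_1$ is positive at $s=1$, and $R$ has a simple pole there with positive residue.

\subsection*{Conventions}
Throughout, $\Lambda=T^\nu$ with $\nu>0$ fixed and sufficiently small. We write $X\lesssim Y$, or $X=\tO(Y)$, if $X\ll\Lambda^BY$. The letters $B$ and $\delta$ denote positive constants that are \emph{independent of $\nu$}; they may depend on $\phi$ and change from line to line. Negligible means $O_A(T^{-A})$ for every $A$.

A smooth function is \emph{tame} if it is supported where its variables are $\lesssim1$, and its derivatives of order $j$ are $O_j(\Lambda^{B(j+1)})$. In a variable that is positive by nature, such as $c/T$ for a modulus $c$, we also require the support to lie in $x\gtrsim1$. By Fourier series, a tame function is, up to a negligible error, a linear combination of $\lesssim1$ fixed products of tame functions of one variable, with coefficients $\lesssim1$. This is how we separate variables. Any of our statements may be applied with $\Lambda T^\eta$ in place of $\Lambda$, for small $\eta$, at the cost of a factor $T^{O(\eta)}$.

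The letters $V,w,w'$ denote tame functions supported in $[\frac12,3]$. Finally, $\omega\ge0$ is a fixed even Schwartz function with $\omega\ge1$ on $[-1,1]$ and with $\widehat\omega$ compactly supported.

\section{Main result}
For a Dirichlet series $F$ put
\[
\mathcal P_\fa(t;F)=\frac{2t}{\pi^2}\Res_{s=0}\ \frac{\Gamma_\fa(s)\widetilde\Gamma_\fa(s)}{|\Gamma_\fa(0)|^2}\Big(\frac t\pi\Big)^{3s}\frac{F(1+2s)}s .
\]

\begin{theorem}\label{thm:main}
There are constants $a_\phi>0$, $b_\phi\in\R$ and $\delta_\phi>0$ such that
\[
\sum_{t_j\le T}|L(u_j\times\phi,\tfrac12+it_j)|^2=a_\phi T^2\log T+b_\phi T^2+O_\phi(T^{2-\delta_\phi}).
\]
More precisely, for each parity $\fa$,
\begin{equation}\label{eq:main}
\sum_{\substack{t_j\le T\\ \fa_j=\fa}}|L(u_j\times\phi,\tfrac12+it_j)|^2=\int_0^T\mathcal P_\fa(t;R)\,dt+O_\phi(T^{2-\delta_\phi}),
\end{equation}
so that $a_\phi=3\pi^{-2}\Res_{s=1}R(s)$. If the weights $\alpha_j$ are inserted, then \eqref{eq:main} holds with $R_1$ in place of $R$.
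\end{theorem}

The theorem is unconditional, and $\phi$ need not be self-dual. The exponent $\delta_\phi$ is small and we have not computed it. In particular we do not shorten the intervals in the upper bound of \cite{Qi}.

The root number is handled by the next result, in which $\phi$ plays no part.

\begin{theorem}\label{thm:root}
Let $\eta>0$ be sufficiently small, and let $\kappa\lesssim1$ be a positive integer. For any complex numbers $b(l,k)$ supported on $l,k\ge1$ with $l^2k\le T^{2-\eta}$,
\[
\int V\Big(\frac tT\Big)\Big(\frac t{\pi e}\Big)^{6it}\kappa^{2it}\sum_{l,k}\frac{b(l,k)\lambda(k)}{(l^2k)^{it}}\dm\lesssim T^{2-\eta/2}\|b\|_2 .
\]
\end{theorem}

\begin{theorem}\label{thm:first}
For some $\delta_\phi>0$,
\[
\sum_{t_j\le T}\alpha_jL(u_j\times\phi,\tfrac12+it_j)=\frac{T^2}{\pi^2}+O_\phi(T^{2-\delta_\phi}).
\]
\end{theorem}

We write $|\cL(0)|^2$ in terms of products of two sums of lengths $P\ge P'$, where $PP'\lesssim T^3$. There are three ranges.
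\begin{itemize}
\item For $P\le T^{2-\eta}$ the off-diagonal terms are small, by the methods of Qi \cite{Qi} and L.~Li \cite{Li}.
\item For $P$ close to $T^2$ we apply Cauchy's inequality and then use the equidistribution of horospheres, in the spirit of \cite{V}.
\item For $P\ge T^{2+\eta}$ we apply the functional equation to the longer sum, as was done for Dirichlet $L$-functions in \cite{CLMR}, and use Theorem \ref{thm:root}.
\end{itemize}
Theorem \ref{thm:root} is reduced to finding cancellation in $\sum S(1,k;c)S(1,k;c')$ over $c-c'-dk=h$. For $h=0$ this is a sum of $GL(3)$ Kloosterman sums, and we use spectral theory. For $h\ne0$ we use an elementary argument based on two commuting approximate symmetries.

\section{Approximate functional equation}
Put
\[
\cL_P=\sum_{l,m}\frac{a(l,m)\lambda(m)}{(l^2m)^{it}},\qquad a(l,m)=\frac{A(l,m)}{l\sqrt m}\,w\Big(\frac{l^2m}P\Big),
\]
and define $\cL_{P'}$ in the same way with $w'$. By Rankin--Selberg theory, $\|a\|_2\lesssim1$. The core of the paper is the following statement.

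\begin{prop}\label{prop:core}
If $\kappa\lesssim1$ and $PP'\lesssim T^3$, then
\[
\int V\Big(\frac tT\Big)\lambda(\kappa^2)\cL_P\overline{\cL_{P'}}\dm
=\int V\Big(\frac tT\Big)\frac{t\,dt}{\pi^2}\sum_N\frac{r_\kappa(N)}Nw\Big(\frac NP\Big)\overline{w'\Big(\frac N{P'}\Big)}+\tO(T^{2-\delta}).
\]
\end{prop}

Assume this for the moment, and let
\[
G_t(s)=\frac{\Gamma_\fa(s)\widetilde\Gamma_\fa(s)}{|\Gamma_\fa(0)|^2}\cdot\frac{\Gamma_\fa(s+2it)\widetilde\Gamma_\fa(s-2it)}{|\Gamma_\fa(2it)|^2}.
\]
By \eqref{eq:FE}, the function $G_t(s)\cL(s)\widetilde\cL(s)$ is entire and even. Therefore
\[
|\cL(0)|^2=\frac1{\pi i}\int_{(2)}G_t(s)\cL(s)\widetilde\cL(s)e^{s^2}\frac{ds}s .
\]
Insert smooth dyadic partitions of unity into both Dirichlet series. Moving the contour to the right shows that only $PP'\lesssim T^3$ matters. For these terms we move to $\Re s=1/\log T$ and truncate at $|\Im s|=\log T$. By Stirling's formula the second factor of $G_t(s)$ is $(t/\pi)^{3s}(1+O((1+|s|)^2/t))$, with corresponding bounds for its derivatives, so $V(t/T)G_t(s)$ is tame in $t/T$. We apply Proposition \ref{prop:core} and reassemble the partitions. The sum over $N$ becomes $R_\kappa(1+2s)$. Moving to $\Re s=-\frac1{10}$ gives
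\begin{equation}\label{eq:twisted}
\int V\Big(\frac tT\Big)\lambda(\kappa^2)|\cL(0)|^2\dm=\int V\Big(\frac tT\Big)\mathcal P_\fa(t;R_\kappa)\,dt+\tO(T^{2-\delta}).
\end{equation}

\section{Initial reductions}
\subsection{Deduction of Theorem \ref{thm:main}}
For $u=E_t$ we have $\cL(0)=L(\phi,\frac12)L(\phi,\frac12+2it)$. By \eqref{eq:gallagher} below, the continuous spectrum contributes $\tO(T^{3/2})$ to \eqref{eq:twisted}. Take for $V$ a majorant or a minorant of the indicator function of $[1,2]$, with transitions of width $\Lambda^{-1}$. By positivity and dyadic summation, the case $\kappa=1$ of \eqref{eq:twisted} gives the weighted form of \eqref{eq:main}.

We remove the weights as in \cite{Luo3}. By Luo's density theorem \cite{Luo2} there is an $\eta_0>0$ such that, for all but $O(T^{1/5})$ of the $t_j\le3T$, the function $L(\mathrm{sym}^2u_j,s)$ has no zero with $\Re s\ge1-\eta_0$ and $|\Im s|\le\log^3T$. For these forms, the Borel--Carath\'eodory and three circles theorems bound it by $T^\varepsilon$ when $\Re s\ge1-\eta_0/2$ and $|\Im s|\le\log^2T$. Since $\sum_\kappa\lambda_j(\kappa^2)\kappa^{-s}=L(\mathrm{sym}^2u_j,s)/\zeta(2s)$, a contour shift gives
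\[
\frac1{\alpha_j}=\frac{\zeta(2)}2\sum_{\kappa\le\Lambda^2}\frac{\lambda_j(\kappa^2)}\kappa e^{-\kappa/\Lambda}+O(\Lambda^{-\eta_0/3}).
\]
For the exceptional forms, both $\alpha_j^{-1}$ and the sum over $\kappa$ are $\lesssim1$. By the convexity bound these forms contribute $\tO(T^{1/5+3/2})$. Now \eqref{eq:twisted} and \eqref{eq:Rk} give \eqref{eq:main}, once $\nu$ is fixed small enough.

\subsection{The three ranges}
In Proposition \ref{prop:core} we may assume $P'\le P$, by conjugation. The Hecke relations give
\begin{equation}\label{eq:B}
\mathcal B:=\lambda(\kappa^2)\kappa^{-2it}\cL_{P'}=\sum_{l',n}\frac{b(l',n)\lambda(n)}{(l'^2n)^{it}}.
\end{equation}
Here the term $(l_0,n_0)$ of $\cL_{P'}$ contributes to $(l',n)=(dl_0,\kappa^2n_0/d^2)$ for each $d\mid(\kappa^2,n_0)$. Thus $l'^2n\asymp\kappa^2P'$ and $\|b\|_2\lesssim1$.

In Section \ref{sec:off} we prove Proposition \ref{prop:core} for $P\le T^{2+\eta}$, where $\eta>0$ is a small constant. Suppose here that $P>T^{2+\eta}$. Mellin inversion and \eqref{eq:FE} give
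\[
\cL_P=\frac{(-1)^\fa}{2\pi i}\int_{(2)}\Big(\int_0^\infty\frac{w(x)\,dx}{x^{1+z}}\Big)P^{-z}\,\frac{\widetilde\Gamma_\fa(z)\widetilde\Gamma_\fa(z-2it)}{\Gamma_\fa(-z)\Gamma_\fa(2it-z)}\,\widetilde\cL(z)\,dz .
\]
The gamma quotient is holomorphic for $\Re z\ge0$, and it is $\ll((1+|z|)(t+|z|))^{3\Re z}$. Split $\widetilde\cL$ into dyadic pieces of length $P''$. Only $P''\lesssim T^3/P$ matters, and for these pieces we move to $\Re z=0$ and truncate to $|z|\lesssim1$. By Stirling's formula, $V(t/T)\overline{\cL_P}$ is then, up to a negligible error, a superposition of total mass $\lesssim1$ of expressions
\begin{equation}\label{eq:dual}
V_1(t/T)\,(t/\pi e)^{6it}\,\cL_{P''},\qquad P''\lesssim T^3/P,
\end{equation}
with $V_1$ tame.

Now $\lambda(\kappa^2)\cL_{P''}\cL_{P'}=\kappa^{2it}\cL_{P''}\mathcal B$. By the Hecke relations, $\cL_{P''}\mathcal B$ is a sum of the shape in Theorem \ref{thm:root}, supported on $l^2k\lesssim T^{2-2\eta}$. Its coefficients have norm $\lesssim1$, by the divisor bound. So Theorem \ref{thm:root} proves Proposition \ref{prop:core} in this range, where the main term vanishes.

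\section{The Kuznetsov formula and the large sieve}
\begin{lemma}\label{lem:kuz}
Let $\psi(t)=V(t/T)y^{it}(t/\pi e)^{i\beta t}$, where $\beta\in\{0,6\}$ and $T^{-5}\le y\le T^5$. Put $\psi^*(r)=\frac2\pi\int_0^\infty\psi(t)te^{-2itr}dt$. For $m,n\le T^5$,
\begin{multline*}
\int\psi(t)\lambda(m)\lambda(n)\dm=\frac{\delta_{m=n}}{\pi^2}\int_0^\infty\psi(t)t\,dt+O(T^{-100})\\
+\frac1{2\pi}\sum_{\sigma,\varsigma=\pm1}\sigma^\fa\sum_{c\le T^{300}}\frac{S(m,\sigma n;c)}c\int_\R\psi^*(r)\,e\Big(\varsigma\frac{\sqrt{mn}\,(e^r+\sigma e^{-r})}c\Big)dr .
\end{multline*}
\end{lemma}
\begin{proof}
We have $\int\psi^*=0$. For $|r|\ge10\log T$, the function $\psi^*$ and its derivatives are $O_A((T|r|)^{-A})$. Cut $\psi^*$ off smoothly there, and add a negligible bump so that the integral remains zero. Call the result $\psi_1^*$. Then $(t\tanh\pi t)^{-1}\int\psi_1^*(r)\cos(2tr)\,dr$ is an admissible test function in the Kuznetsov formulas of both signs \cite[Theorems 2.2 and 2.4]{Mo}. On $\R$ it differs from $\psi(|t|)$ by $O_A(T^{-A}(1+|t|)^{-A})$.

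The Mehler--Sonine integrals show that its two Bessel transforms are
\[
\frac2\pi\int\psi_1^*(r)\cos(x\cosh r)\,dr,\qquad \frac2\pi\int\psi_1^*(r)\cos(x\sinh r)\,dr,
\]
where $x=4\pi\sqrt{mn}/c$. These are $O(T^{30}/c)$, since $\int\psi_1^*=0$. By Weil's bound we may truncate the sum over $c$, and then restore $\psi^*$.
\end{proof}

Following L.~Li \cite{Li}, we control additive twists by Dirichlet twists. The approximate functional equation and Gallagher's large sieve \cite{Ga} give (see \cite[Lemma 2.8]{Li})
\begin{equation}\label{eq:gallagher}
\sum_{r\le Q}\ \sumstar_{\chi\bmod r}\int_{-Z}^Z|L(\phi\times\chi,\tfrac12+iy)|^2dy\ll(Q^2Z+(QZ)^{3/2})^{1+\varepsilon}\qquad(Q,Z\ge1).
\end{equation}
For rational $\alpha$ let $\mathcal D_l(s,\alpha)=\sum_mA(l,m)e(m\alpha)m^{-s}$, and put
\[
\mathcal N_l(\alpha;Z)=\int_{-Z}^Z|\mathcal D_l(\tfrac12+iy,\alpha)|^2dy .
\]

\begin{lemma}\label{lem:sieve}
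Let $Q,Z\ge1$, and suppose that all parameters are $\le T^{O(1)}$. Then
\begin{equation}\label{eq:N}
\sum_{r\le Q}\sum_{x\bmod r}\mathcal N_l(x/r;Z)\lesssim l^{5/7}Q^2Z^{3/2}.
\end{equation}
If the $W_i$ are uniformly tame, and the points $z_i\in[-Z,Z]$ are $\gtrsim1$ apart, then
\begin{equation}\label{eq:bessel}
\sum_i\Big|\sum_m\frac{A(l,m)}{\sqrt m}\,e\Big(m\alpha+\frac{mz_i}N\Big)W_i\Big(\frac mN\Big)\Big|^2\lesssim\mathcal N_l(\alpha;\Lambda^BZ)+T^{-100}.
\end{equation}
\end{lemma}
\begin{proof}
It is enough to prove \eqref{eq:N} for reduced fractions. Separating the part of $m$ that is coprime to $lr$, we get
\[
\mathcal D_l\Big(s,\frac xr\Big)=\frac1{\varphi(r)}\sum_{\chi\bmod r}\chi(x)L^{(lr)}(\phi\times\chi,s)\sum_{m_0\mid(lr)^\infty}\frac{A(l,m_0)}{m_0^s}\sum_{a\bmod r}\bar\chi(a)e\Big(\frac{am_0}r\Big).
\]
This is holomorphic for $\Re s\ge\frac12$. If $\chi$ has conductor $r/k$, the Gauss sum is at most $(r/k)^{1/2}(m_0,k)$. So the sum over $m_0$ is $\lesssim r^{1/2}(lk)^{5/14}$, and the omitted Euler factors are $\lesssim1$. Orthogonality in $x$ and \eqref{eq:gallagher} now give the bound $\sum_k(lk)^{5/7}(Q/k)^2Z^{3/2}$. This proves \eqref{eq:N}.

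For \eqref{eq:bessel}, use Mellin inversion on the critical line. The Mellin transforms of $W_i(x)e(z_ix)$ are negligible for $|y|>\Lambda^BZ$. By Plancherel's theorem their inner products are $\lesssim(1+|z_i-z_j|)^{-2}$. Bessel's inequality completes the proof.
\end{proof}

We shall use the following change of variables three times.

\begin{lemma}\label{lem:pairs}
Consider integer tuples $(l,c,d,c',d')$ with $l,c,c'\ge1$, $(c,d)=(c',d')=1$ and $D:=dc'-d'c\ne0$, taken modulo $(d,d')\mapsto(d+c,d'+c')$. Put $C=lc$ and $C'=lc'$. These tuples are in bijection with the tuples $(D,X,C,C')$ such that
\[
D\ne0,\qquad X\in(\Z/D\Z)^*,\qquad C,C'\ge1,\qquad C'\equiv XC\pmod D.
\]
Under this bijection,
\[
\frac{\bar d}c\equiv-\frac XD+\frac{C'}{CD},\qquad\frac{\overline{d'}}{c'}\equiv\frac{\overline X}D-\frac C{C'D}\pmod1.
\]
\end{lemma}
\begin{proof}
Choose $\gamma,\gamma'\in SL(2,\Z)$ with bottom rows $(c,d)$, $(c',d')$, and let $a,a'$ be their upper left entries. Write $\gamma\gamma'^{-1}=\left(\begin{smallmatrix}X&*\\-D&\overline X\end{smallmatrix}\right)$. Then $c'=Da+Xc$ and $c=\overline Xc'-Da'$, which gives the two congruences. Fixing representatives of $X$ and $\overline X$ modulo $D$ removes the freedom in the choice of $\gamma$ and $\gamma'$. The remaining data are $l$ and the primitive vector $(a,c)$. Together they amount to an arbitrary integer vector $(la,C)$ with $C,C'\ge1$, where $C'=Dla+XC$.
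\end{proof}

\section{The off-diagonal terms}\label{sec:off}
In this section $P'\le P\le T^{2+\eta}$, and we write $\ell=\kappa l$. By \eqref{eq:B}, the integrand of Proposition \ref{prop:core} is $V(t/T)\kappa^{-2it}\cL_P\overline{\mathcal B}$. We apply Lemma \ref{lem:kuz} with $y=l'^2n/(\ell^2m)$.

On the diagonal $m=n$, the integral over $t$ is negligible unless $\ell=l'$, because $\min(\ell,l')\lesssim T^{3/4}$. The coefficient of $\lambda(m)$ in $\lambda(\kappa^2)\lambda(n_0)$ equals the coefficient of $\lambda(\kappa^2)$ in $\lambda(m)\lambda(n_0)$. So the diagonal gives the main term of Proposition \ref{prop:core}.

The other terms are a combination of four sums
\begin{equation}\label{eq:O}
\mathcal O=T\sum_{l,l',c}\frac1c\sum_{m,n}a(l,m)\overline{b(l',n)}\sumstar_{d\bmod c}\int V^*(v)\,e\Big(\pm m\frac{\bar d+\ell e^{v/T}/l'}c\pm n\frac{d+l'e^{-v/T}/\ell}c\Big)dv,
\end{equation}
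with independent signs, where $V^*(v)=\int xV(x)e^{2ixv}dx$. The function $V^*$ is negligible unless $v\lesssim1$, and all its moments vanish. Taylor expansion in $v$ therefore restricts the sum to $cll'\lesssim P/T$. If $P'\le P/100$, integration by parts also restricts it to $cll'\gtrsim P/T$.

\subsection{Short sums}
\begin{lemma}\label{lem:short}
We have $\mathcal O\lesssim P$. The terms with $l>L$ contribute $\lesssim PL^{-1/7}$.
\end{lemma}
\begin{proof}
Consider the terms with $cll'\asymp C$, and put $Z=1+P/(TC)$. The sum over $m$ is $l^{-1}$ times a sum as in \eqref{eq:bessel}, with $N=P/l^2$ and $\alpha=\pm(\bar dl'+\ell)/(cl')$. The parameter $z$ satisfies $z\lesssim Z$ and $|dz/dv|\gtrsim Z$. For given $l$, each pair consisting of $r=cl'\ll C/l$ and a numerator modulo $r$ occurs $\lesssim1$ times. By Lemma \ref{lem:sieve},
\[
\sum_{l',c,d}\int_{v\lesssim1}\Big|l\sum_m\cdots\Big|^2dv\lesssim l^{5/7}(C/l)^2Z^{1/2}.
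\]
The same bound, with $l$ and $l'$ exchanged, holds for the sum over $n$. Indeed, detecting the divisibility condition in \eqref{eq:B} by additive characters expresses it through $\lesssim1$ sums of the same kind. Denominators and multiplicities grow only by factors $\lesssim1$.

By Cauchy's inequality these terms contribute $\lesssim TCZ^{1/2}\lesssim P$. The restriction to $l>L$ gains the factor $(\sum_{l>L}l^{-9/7})^{1/2}$.
\end{proof}

\subsection{The transition range}
\begin{prop}\label{prop:trans}
If $T^2\lesssim P\lesssim T^2$, then $\mathcal O\lesssim T^{2-\delta}$.
\end{prop}
Applied with $\Lambda T^\eta$ in place of $\Lambda$, this covers $T^{2-\eta}\le P\le T^{2+\eta}$ when $\eta$ is small. Lemma \ref{lem:short} covers $P\le T^{2-\eta}$. The saving comes from the next lemma.

\begin{lemma}\label{lem:horo}
Let $l\lesssim1$, let $0<|q|\lesssim1$, and let $W$ be tame. Then
\[
\sum_{\substack{r\ge1,\ x\in\Z\\(x(x-q),r)=1}}\ \sum_{m,m'}\frac{A(l,m)\overline{A(l,m')}}{\sqrt{mm'}}\,e\Big(\pm\frac{m\bar x-m'\overline{(x-q)}}r\Big)W\Big(\frac rT,\frac xT,\frac m{T^2},\frac{m'}{T^2}\Big)\lesssim T^{2-\delta}.
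\]
\end{lemma}
\begin{proof}
Write $p\in\Z^2$ as $k(r,x)$ with $(r,x)=1$, and call $k\ge1$ the content of $p$. For tame $W_1,W_2$ put
\[
f_i(p)=\sum_m\frac{A(k,m)}{\sqrt m}\,e\Big(\pm\frac{m\bar x}r\Big)W_i\Big(\frac pT,\frac{k^2m}{T^2}\Big).
\]
After separating variables, we must bound $\sum f_1(p)\overline{f_2(p-v)}$, where $v=(0,lq)$ and both $p$ and $p-v$ have content $l$.

By Lemma \ref{lem:sieve}, the sum of $|f_i(p)|^2$ over the $p$ of content $k$ is $\lesssim T^2k^{-9/7}$. We detect the two content conditions by M\"obius inversion and truncate the M\"obius variables $e_1,e_2$ at $E$. This costs $\tO(T^2E^{-1/7})$. Taking $E$ to be a small power of $T$, we are left with the sums over $le_1\mid p$ and $le_2\mid p-v$, and we may assume $e_1,e_2\lesssim1$.

Let $u(\xi)=\left(\begin{smallmatrix}I_2&\xi\\&1\end{smallmatrix}\right)$ for $\xi\in\R^2$, and let $a_T=\diag(T^{-1},T^{-1},1)\in PGL(3,\R)$. Take a smooth vector $\varphi$ in the representation generated by $\phi$, and let $\mathcal W$ be the restriction of its Whittaker function to $GL(2,\R)$. The Fourier expansion of $\varphi$ \cite[Chapter 6]{Go} gives
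\[
\varphi(u(\xi)a_T)=\sum_{p=k(r,x)}e(p\cdot\xi)\sum_{m\ne0}\frac{A(k,|m|)}{k|m|}\,e\Big(\frac{m\bar x}r\Big)\,\mathcal W\begin{pmatrix}0&-km/(rT)\\kr/T&kx/T\end{pmatrix},
\]
provided $\mathcal W$ is supported where the lower left entry is positive. The matrix here has bottom row $p/T$ and determinant $k^2m/T^2$.

By a theorem of Jacquet \cite[Proposition 5]{Ja}, every smooth equivariant function $\mathcal W$ that is compactly supported modulo the unipotent subgroup occurs in this way, and $\varphi$ depends continuously on $\mathcal W$. A tame $\mathcal W$ is a sum of $\lesssim1$ translates, by matrices of norm $\lesssim1$, of functions with a fixed support. Hence there are cusp forms $\varphi_1,\varphi_2$, whose derivatives of any fixed order are $\lesssim1$, such that
\[
\sum_pf_i(p)e(p\cdot\xi)=T\varphi_i(u(\xi)a_T).
\]

Let $\Phi_i(g)$ be the average of $\varphi_i(u(j/le_i)g)$ over $j\in(\Z/le_i\Z)^2$. Then $\Phi=\Phi_1\overline{\Phi_2}$ is left invariant under the principal congruence subgroup of level $M=(le_1e_2)^2$. Our sum equals
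\[
\frac{T^2}{M^2}\int_{[0,M]^2}\Phi(u(\xi)a_T)\,e(-v\cdot\xi)\,d\xi .
\]
We finish with the thickening argument of Margulis (see \cite{KM}). Replace $u(\xi)$ by $u(\xi)\bar p$, and average smoothly over the $\bar p$ in the opposite parabolic subgroup that lie within $\rho$ of the identity. The map $\bar p\mapsto a_T^{-1}\bar pa_T$ does not expand, so the integral changes by $\tO(\rho)$. It becomes the matrix coefficient at $a_T$ of $\Phi$ against a smooth function, which has mean zero because $v\ne0$. By property (T) for $SL(3,\R)$, this coefficient is $\lesssim\rho^{-O(1)}T^{-\delta}$. We take $\rho$ to be a small negative power of $T$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:trans}]
By Lemma \ref{lem:short} we may discard the $l$ that exceed a small power of $T$. So it suffices to treat a single $l\lesssim1$. Here $P'\lesssim T$, and hence $T\lesssim cl'\lesssim T$. Fix $v$ and separate variables in \eqref{eq:O}. We must show that
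\[
\mathcal Z=\sum_{l',n}b(l',n)\sum_c\frac{W(cl'/T)}c\sumstar_{d\bmod c}F\Big(\frac{\bar d+\ell/l'}c\Big)e\Big(\pm n\frac{d+l'/\ell}c\Big)\lesssim T^{1-\delta}.
\]
Here $F(\alpha)=\sum_mA(l,m)m^{-1/2}W_1(m/T^2)e(\pm m\alpha)$, and $W,W_1$ are tame. Of the new coefficients $b$ we use only that $\|b\|_2\lesssim1$ and that $l'^2n\lesssim T$ on their support.

Let $H$ be a small power of $T$, and put $K=T^2/H$. Apply Cauchy's inequality, insert the majorant $\omega(l'^2n/K)$, and use Poisson summation in $n\in\Z$. We obtain a sum over the tuples of Lemma \ref{lem:pairs}, with $l'$ in place of $l$ and with $D=0$ now allowed:
\[
|\mathcal Z|^2\lesssim K\sum\frac{W(C/T)\overline{W(C'/T)}}{CC'}\,F\Big(\frac{\bar d}c+\frac\ell C\Big)\overline{F\Big(\frac{\overline{d'}}{c'}+\frac\ell{C'}\Big)}\,\widehat\omega\Big(\frac{Kh}{\ell CC'}\Big),
\]
where $h=\ell D+C'-C$. Thus $|\mathcal Z|^2\lesssim H^{-1}\sum_{|h|\lesssim H}|\mathcal Z_h|$, where $\mathcal Z_h$ is the sum of $F\overline F$ over the tuples with given $h$, against a tame function of $(C/T,C'/T)$. It suffices to prove that
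\begin{equation}\label{eq:Zh}
\mathcal Z_0\lesssim T^2,\qquad\mathcal Z_h\lesssim H^{O(1)}T^{2-\delta}\quad(h\ne0).
\end{equation}

The terms with $D=0$ have $h=0$, and they contribute $\lesssim T^2$ by Lemma \ref{lem:sieve}. For $D\ne0$, Lemma \ref{lem:pairs} shows that the two arguments of $F$ are
\[
\frac{1-X}D+\frac h{CD},\qquad\frac{\overline X-1}D+\frac h{C'D}.
\]
As in \cite{Luo1}, write $D=qr$ with $r\ge1$ and $|q|=(X-1,D)$. Then $X\equiv1-q\bar x$ and $\overline X\equiv1+q\overline{(x-q)}$ modulo $D$, where $x$ runs over the classes modulo $r$ with $(x(x-q),r)=1$. The congruence $C'\equiv XC$ becomes
\begin{equation}\label{eq:cong}
q\mid h,\qquad C\equiv-xh/q\pmod r.
\end{equation}
The arguments of $F$ become
\[
\frac{\bar x}r+\frac h{Cqr},\qquad\frac{\overline{x-q}}r+\frac h{C'qr},\qquad\text{where }C'=C+h-\ell qr .
\]
Note that $|q|r\lesssim T$. If $h=0$, each $r$ admits $\lesssim(T/r)^2$ pairs $(q,C)$. So Lemma \ref{lem:sieve} gives $\mathcal Z_0\lesssim T^2$.

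Let $h\ne0$, replace $\Lambda$ by $\Lambda H$, and fix $q\mid h$. Split the sum over $r$ smoothly into ranges $r\asymp Q$. As $C$ runs over the progression \eqref{eq:cong}, the numbers $T^2h/(Cqr)$ are $\lesssim T/Q$ and are $\gtrsim1$ apart. The same holds with $C'$ in place of $C$. By Cauchy's inequality and Lemma \ref{lem:sieve}, this range contributes $\lesssim Q^2(T/Q)^{3/2}$. This is acceptable if $Q\le T^{1-\eta'}$, for any fixed $\eta'>0$.

For larger $Q$ write $C=sr-xh/q$, where now $x\in\Z$ and $0\le s<|h/q|$. For each $s$ we obtain a sum as in Lemma \ref{lem:horo}, with $\Lambda HT^{\eta'}$ in place of $\Lambda$. Choosing $\eta'$ small proves \eqref{eq:Zh}.
\end{proof}

\section{The root number}
In this section we deduce Theorem \ref{thm:root} from the following estimate, which is proved in Section \ref{sec:kl}.

\begin{prop}\label{prop:kl}
Let $1\le d\lesssim1$ and $|h|\lesssim1$ be integers, and let $W$ be tame. Then
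\[
\Sigma:=\sum_{\substack{c,c'\ge1,\ k\in\Z\\c-c'-dk=h}}S(1,k;c)S(1,k;c')\,W\Big(\frac cT,\frac{c'}T\Big)\lesssim T^{3-\delta}.
\]
\end{prop}

\subsection{Reduction to a mean square}
Put $H=T^\eta$ and $K=T^2/H$, and let $\mathcal X$ be the integral in Theorem \ref{thm:root}. Apply Lemma \ref{lem:kuz} to $\lambda(1)\lambda(k)$. We use stationary phase in the uniform form of \cite{KPY}. With $z=l\sqrt k\,e^r/\kappa$ it gives, up to a negligible error,
\[
\psi^*(r)=T^{3/2}V_1(z/T^3)\,e(-3z^{1/3}).
\]
Here $V_1$ is tame and supported in a fixed compact subset of $(0,\infty)$, and so is $V_2$ below. In particular the diagonal term, which is a multiple of $\psi^*(0)$, is negligible.

Put $C=lc$. The phase of the integral over $r$ is
\[
-3z^{1/3}+\varsigma\frac{\kappa z}C+\varsigma\sigma\frac{l^2k}{\kappa zC}.
\]
The last term is always $O(T^{-1})$, so the integral is negligible unless $\varsigma=1$ and $C\asymp\kappa T^2$. The last term is then $O(T^{-3})$, and by Weil's bound it may be dropped at a total cost of $\tO(T\|b\|_2)$. The stationary point is $z=(C/\kappa)^{3/2}$. We obtain
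\[
\mathcal X=\frac1T\sum_{\sigma=\pm1}\sigma^\fa\sum_{l,k}l\,b(l,k)\sum_cS(1,\sigma k;c)G(lc)+\tO(T\|b\|_2),
\]
where $G(C)=e(-2\sqrt{C/\kappa})\,V_2(C/\kappa T^2)$. Let
\[
\mathcal Y=\sum_{l\ge1}\sum_{k\in\Z}\frac{l^2}K\,\omega\Big(\frac{l^2k}K\Big)\Big|\sum_cS(1,k;c)G(lc)\Big|^2,
\]
and let $\mathcal Y_0$ be the part with $k=0$. Cauchy's inequality gives
\[
|\mathcal X|^2\lesssim\big(H^{-1}(\mathcal Y-\mathcal Y_0)+T^2\big)\|b\|_2^2 .
\]
It is therefore enough to show that both $\mathcal Y$ and $\mathcal Y_0$ equal $\mathcal T+\tO(T^4)$, where
\[
\mathcal T=\frac{\omega(0)}K\sum_{c\ge1}\frac{\mu^2(c)}{c^3}\int_0^\infty C^2|G(C)|^2dC .
\]

For $\mathcal Y_0$ we use $S(1,0;c)=\mu(c)$ and open the square. The terms with $c>T\Lambda^{-B}$ have $l\lesssim T$, and they contribute $\lesssim T^5/K\le T^4$. Let $c\le T\Lambda^{-B}$, with $B$ large. If $c\ne c'$, the phase of the sum over $l$ has size $\asymp T|c-c'|/c\ge\Lambda^B$ and derivative $O(\Lambda^{-B})$. That sum is then negligible, by Poisson summation. The terms with $c=c'$ give $\mathcal T+\tO(T^4)$.

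\subsection{A duality for $\mathcal Y$}
Poisson summation in $k$ gives, in the notation of Lemma \ref{lem:pairs},
\[
\mathcal Y=\sum_{l,c,d,c',d'}e\Big(\frac{\bar d}c-\frac{\overline{d'}}{c'}\Big)G(C)\overline{G(C')}\,\widehat\omega\Big(\frac{KD}{CC'}\Big).
\]
The terms with $D=0$ contribute $\tO(T^4)$. The terms with $D<0$ are conjugate to those with $D>0$. Let $\mathcal Y_+$ be the sum over $D>0$. By Lemma \ref{lem:pairs},
\begin{equation}\label{eq:phase}
\frac{\bar d}c-\frac{\overline{d'}}{c'}\equiv-\frac{X+\overline X}D+\frac1D\Big(\frac C{C'}+\frac{C'}C\Big)\pmod 1.
\end{equation}

Fix $D$ and $X$, and apply Poisson summation over the lattice $C'\equiv XC\pmod D$. This lattice has covolume $D$, and its dual characters are $e((nC-n'C')/D)$ with $n'\equiv\overline Xn\pmod D$. The stationary point is at $C=D^2/(\kappa n^2)$ and $C'=D^2/(\kappa n'^2)$. Up to a negligible error, we find that
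\[
\mathcal Y_+=\sum_{D,X}\ \sum_{n'\equiv\overline Xn}e\Big(-\frac{X+\overline X}D+\frac1D\Big(\frac n{n'}+\frac{n'}n\Big)\Big)\,e\Big(\frac D{\kappa n'}-\frac D{\kappa n}\Big)\frac{U(n,n',D)}D .
\]
The function $U$ is supported on $n\asymp n'\asymp D/(\kappa T)\lesssim TH$. Its derivatives of order $j$ with respect to $\log n$, $\log n'$ and $\log D$ are $O_j(T^3\Lambda^{B(j+1)})$. The leading term of the stationary phase expansion gives
\begin{equation}\label{eq:U}
U(n,n,D)=2\kappa^{1/2}C^{3/2}|G(C)|^2\,\widehat\omega(KD/C^2)+\tO(T^2),\qquad C=D^2/(\kappa n^2).
\end{equation}

Now apply Lemma \ref{lem:pairs} in the opposite direction to $(D,\overline X,n,n')$. This gives new variables $l,c,d,c',d'$, with $n=lc$ and $n'=lc'$. By \eqref{eq:phase}, the first exponential is $e(\bar d/c-\overline{d'}/c')$. The second is $e(y(c-c')/\kappa l)$, where $y=d/c-d'/c'=D/(cc')$. Poisson summation over $y$ in its class modulo $1$ gives
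\begin{equation}\label{eq:Yplus}
\mathcal Y_+=\sum_{l,c,c'}\sum_{k\in\Z}\frac{S(1,k;c)S(1,k;c')}{cc'}\int_0^\infty U(n,n',D)\,e\Big(\frac{Dhl}{\kappa nn'}\Big)\frac{dD}D,
\end{equation}
where $h=c-c'-\kappa lk$. The integral is $\lesssim T^3$, and it is negligible unless $|h|l\lesssim n/T\lesssim H$.

\subsection{Evaluation of \eqref{eq:Yplus}}
There are three kinds of terms.

First let $h=k=0$, so that $c=c'$. By \eqref{eq:U}, the integral equals $\mathcal U(n)+\tO(T^2)$, where
\[
\mathcal U(n)=\int_0^\infty(\kappa C)^{1/2}|G(C)|^2\,\widehat\omega(Kn\kappa^{1/2}C^{-3/2})\,dC .
\]
The total variation of $\mathcal U$ is $\lesssim T^3$. Hence $\sum_l\mathcal U(lc)=c^{-1}\int_0^\infty\mathcal U(n)\,dn+\tO(T^3)$. Since $\int_0^\infty\widehat\omega=\frac12\omega(0)$, these terms contribute $\frac12\mathcal T+\tO(T^3H)$.

Next let $h=0$ and $k\ne0$. For fixed $l$, there are $O(N^2/l^3)$ such pairs $(c,c')$ with $n\asymp N$. By Weil's bound they contribute $\lesssim T^3N/l^2$. Since $N\lesssim TH$, the terms with $l>H$ or $n\lesssim T$ contribute $\tO(T^4)$ in total.

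All remaining terms have $l,|h|\lesssim H$ and $T\lesssim n\lesssim TH$. For each $l$ and $h$ they form $T$ times a sum as in Proposition \ref{prop:kl}, with $d=\kappa l$ and with $\Lambda H$ in place of $\Lambda$. (When $h=0$, restoring the terms with $k=0$ costs only $\tO(H^{O(1)}T^2)$.) Their total is $\lesssim H^{O(1)}T^{4-\delta}$, which is $\lesssim T^4$ when $\eta$ is small.

Therefore $\mathcal Y=\mathcal T+\tO(T^4)$, and Theorem \ref{thm:root} follows.

\section{Products of two Kloosterman sums}\label{sec:kl}
It remains to prove Proposition \ref{prop:kl}. Weil's bound gives $\Sigma\lesssim T^3$, so any power saving will do.

\subsection{A function on the torus}
For tame $\Omega$ define
\begin{align*}
\tau_\Omega(x,y)&=T^{-1/2}\sum_{\substack{c\ge1,\ a\in\Z\\(c,a)=1}}e\Big(cx-\frac{\bar a}c\Big)\Omega\Big(\frac cT,cy-a\Big)\\
&=T^{-1/2}\sum_{c,k}\frac{S(1,k;c)}c\,\widehat\Omega\Big(\frac cT,\frac kc\Big)e(cx+ky).
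\end{align*}
The second line is Poisson summation, with the Fourier transform taken in the second variable.

By separation of variables we may assume that $W(u,u')=W_1(u)\overline{W_2(u')}$. Take $\Omega_i(u,\xi)=uW_i(u)\Omega_0(\xi)$. Here $\Omega_0$ is tame and is chosen so that $\widehat\Omega_0=1$, up to a negligible error, at all values of $k/c$ and $k/c'$ that occur in $\Sigma$. Then, up to a negligible error,
\begin{equation}\label{eq:I}
\Sigma=T^3I,\qquad I=\int_{(\R/\Z)^2}g_1(x,y)\overline{g_2(x,y)}\,e(-hx)\,dx\,dy,
\end{equation}
where $g_1(x,y)=\tau_{\Omega_1}(x,y-dx)$ and $g_2=\tau_{\Omega_2}$.

We shall use an elementary identity. If $(c,a)$ is primitive, $(c',a')=(c,a)g$ with $g\in SL(2,\Z)$, and $cc'\ne0$, then
\begin{equation}\label{eq:recip}
\frac{\overline{a'}}{c'}\equiv\frac{\bar a}c-\frac{g_{21}}{cc'}\pmod1.
\end{equation}

\begin{lemma}\label{lem:equi}
There is an absolute constant $\delta_0\in(0,\frac12)$ such that $\int_{\mathcal Q}|\tau_\Omega|^2\lesssim\operatorname{area}(\mathcal Q)$ for every square $\mathcal Q$ of side at least $T^{-\delta_0}$.
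\end{lemma}
\begin{proof}
By Weil's bound, $\int|\tau_\Omega|^2\lesssim1$. We majorize the indicator function of $\mathcal Q$ by a trigonometric polynomial of degree $O(T^{\delta_0})$. It then suffices to prove that
\[
\int|\tau_\Omega|^2e(rx+sy)\,dx\,dy\lesssim T^{-1/2}\qquad(0<|r|+|s|\lesssim1),
\]
and to apply this with $\Lambda T^{\delta_0}$ in place of $\Lambda$.

Put $f(c,a)=e(-\bar a/c)$ on primitive vectors and $f=0$ elsewhere. Open the square, unfold the integral over $y$ by a smooth partition of unity, and substitute $y=(a+\xi)/c$. The integral becomes
\[
T^{-2}\sum_{\substack{v=(r,j)\\|j|\lesssim1}}\ \sum_{p\in\Z^2}f(p)\overline{f(p+v)}\,W_v(p/T),
\]
with $W_v$ tame. If $v=0$ occurs, then $s\ne0$ and the sum over $a$ folds back into a Ramanujan sum $S(0,s;c)$. So this term is $\lesssim T^{-1}$.

If $v\ne0$, choose $g\in SL(2,\Z)$, with entries $\lesssim1$, such that $vg=(0,b)$ with $b\ne0$. By \eqref{eq:recip} we may replace $f(p)\overline{f(p+v)}$ by $f(pg)\overline{f(pg+vg)}$. This changes the inner sum by $\tO(T)$. Write $pg=(c,a)$ and apply Poisson summation in $a$. The inner sum is then
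\[
\lesssim T+\sum_{0<c\lesssim T}\frac Tc\sum_{|n|\lesssim1}\Big|\sum_{\substack{a\bmod c\\(a(a+b),c)=1}}e\Big(\frac{\overline{a+b}-\bar a+na}c\Big)\Big| .
\]
Use Weil's bound at the primes that divide $c$ exactly once and do not divide $b$, and the trivial bound elsewhere. The complete sum is $\lesssim(cc_0)^{1/2}$, where $c_0$ is the squarefull part of $c$. The total is $\lesssim T^{3/2}$, as required.
\end{proof}

Put $J=T^{\delta_0/7}$ and $\Delta=J^{-7}$, and let $q\asymp J^5$ be prime. We regard a pair $(z,\beta)\in\mathbb F_q^2\times\R^2$ as the point $z/q+\beta$ of the torus. For $\mathbf n\in\Z^2$ with $\mathbf n\cdot z\ne1$, and for small $\beta$, define
\[
\rho_{\mathbf n}(z,\beta)=\Big(\frac z{1-\mathbf n\cdot z},\ \frac\beta{1+q\,\mathbf n\cdot\beta}\Big).
\]
Then $\rho_{\mathbf n}\rho_{\mathbf n'}=\rho_{\mathbf n+\mathbf n'}$ wherever both sides are defined.

\begin{lemma}\label{lem:inv}
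If $|j|\le J$ and $jz_2\ne1$ in $\mathbb F_q$, then
\[
\Delta^{-2}\int_{|\beta|\lesssim\Delta}|\tau_\Omega(\rho_{(0,j)}(z,\beta))-\tau_\Omega(z,\beta)|^2d\beta\lesssim J^{-2}.
\]
\end{lemma}
\begin{proof}
Write $(z',\beta')=\rho_{(0,j)}(z,\beta)$ and $\theta=1+qj\beta_2$, and lift $z,z'$ to $\Z^2$. Let $(x,y)$ and $(x',y')$ be the corresponding points of $\R^2$. The equations
\[
c'=c+j(qa-z_2c),\qquad qa'-z_2'c'=qa-z_2c
\]
define a substitution $(c',a')=(c,a)g$ with $\det g=1$ and $g_{21}=qj$. It is integral because $z_2'(1-jz_2)\equiv z_2\pmod q$. With $\xi=cy-a$, a direct calculation gives
\[
c'=\theta c-qj\xi,\qquad c'y'-a'=\xi/\theta,\qquad c'x'\equiv cx-qj\beta_1\xi/\theta\pmod1 .
\]
Together with \eqref{eq:recip}, this shows that $\tau_\Omega(x',y')=\tau_{\Omega'}(x,y)$, where
\[
\Omega'(u,\xi)=e\Big(\frac{qj}{T^2uu'}-\frac{qj\beta_1\xi}\theta\Big)\,\Omega\Big(u',\frac\xi\theta\Big),\qquad u'=\theta u-\frac{qj\xi}T .
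\]
Since $q|j||\beta|\lesssim J^{-1}$ and $q|j|/T\ll J^{-1}$, the function $J(\Omega'-\Omega)$ is tame, uniformly in $\beta$. Expand it in terms of $\lesssim1$ tame functions that do not depend on $\beta$, and apply Lemma \ref{lem:equi} to each of them.
\end{proof}

\subsection{The case $h\ne0$}
By Lemma \ref{lem:inv}, $g_1$ is nearly invariant under the maps $\rho_{j\mathbf n_1}$, where $\mathbf n_1=(-d,1)$. Likewise $g_2$ is nearly invariant under the maps $\rho_{j'\mathbf n_2}$, where $\mathbf n_2=(0,1)$. We shall see that $e(-hx)$ oscillates along the joint orbits.

We first pass to overlapping neighbourhoods of rational points, as in Jutila's circle method \cite{Ju}. Let $\Psi$ be the integrand in \eqref{eq:I}. Let $\chi_\Delta(\beta)=\Delta^{-2}\chi(\beta/\Delta)$, where $\chi$ is a fixed smooth compactly supported probability density. Put $\Psi_\Delta(\cdot)=\int\Psi(\cdot+\beta)\chi_\Delta(\beta)\,d\beta$, and
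\[
I_q=q^{-2}\sum_{z\in\mathbb F_q^2}\Psi_\Delta(z/q)=I+\sum_{\mathbf n\ne0}\widehat{\Psi_\Delta}(q\mathbf n).
\]
Lemma \ref{lem:equi} gives $\Psi_\Delta\lesssim1$. The terms with $|\mathbf n|>\Lambda J^2$ are negligible, and the other vectors $q\mathbf n$ are distinct as $q$ and $\mathbf n$ vary. By Cauchy's inequality and Parseval's identity, $\sum_{q\asymp J^5}|I_q-I|^2\lesssim J^4$. We may therefore fix a prime $q\asymp J^5$ with $I_q-I\lesssim J^{-1/2}$.

Let $\mathbb E$ denote the average over $z$ combined with integration against $\chi_\Delta(\beta)$, so that $I_q=\mathbb E\Psi$. Let $\mathbf n=j\mathbf n_1+j'\mathbf n_2$ with $1\le j,j'\le J$. In the variable $z$, the map $\rho_{\mathbf n}$ is a bijection between the complements of two lines. In the variable $\beta$, it changes the density $\chi_\Delta$ by $\tO(J^{-1}\Delta^{-2})$. By Lemma \ref{lem:equi},
\[
I_q=\mathbb E(\Psi\circ\rho_{\mathbf n})+\tO(J^{-1}).
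\]
Here we may omit the $O(J^2)$ lines in $\mathbb F_q^2$ on which one of the maps with $0\le j,j'\le J$ is undefined. Now use Lemma \ref{lem:inv} and average over $j$ and $j'$. This gives
\[
I_q=\mathbb E\,\frac1{J^2}\sum_{j,j'\le J}(g_1\circ\rho_{j'\mathbf n_2})\,\overline{(g_2\circ\rho_{j\mathbf n_1})}\,M_z(j,j')+\tO(J^{-1}),
\]
where
\[
M_z(j,j')=e\Big(-\frac{hz_1\overline{(1-\mathbf n\cdot z)}}q\Big).
\]
We take undefined entries of $M_z$ to be zero. The double sum is a bilinear form with matrix $M_z$, and this matrix does not depend on $\beta$. By Lemma \ref{lem:equi} again,
\[
I_q\lesssim J^{-1}+J^{-1}\mathbb E\|M_z\|,
\]
where $\|\cdot\|$ is the operator norm.

We use the inequality $\|M_z\|^4\le\operatorname{tr}(M_zM_z^*)^2$. The $z$ with $z_1=0$ contribute at most $J^4/q$ to the average of this trace. Write the others as $z=(1/s,b/s)$, with $s\in\mathbb F_q^*$ and $b\in\mathbb F_q$. The trace is then
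\[
\sum_{j_1,j_2,j_1',j_2'}e\Big(-\frac hq\sum_{i,k\in\{1,2\}}(-1)^{i+k}\,\overline{s-s_{ik}}\Big),\qquad s_{ik}=j_i(b-d)+j_k'b .
\]
Suppose that $j_1\ne j_2$, $j_1'\ne j_2'$ and $b\ne0,d$. Then $s_{11}$ differs from $s_{12}$ and $s_{21}$, so the rational function of $s$ has a pole. Since $0<|h|<q$, Weil's bound shows that the sum over $s$ is $O(q^{1/2})$. Hence
\[
\mathbb E\|M_z\|^4\ll J^3+J^4q^{-1/2}\ll J^3 .
\]
It follows that $I\lesssim J^{-1/4}$. This proves Proposition \ref{prop:kl} for $h\ne0$.

\subsection{The case $h=0$}
Here $\Sigma$ is a part of a sum of $GL(3)$ Kloosterman sums. Cancellation in the full sums of level one is due to Buttcane \cite{Bu}. We need congruence subgroups, and we give a direct argument.

Let $G=SL(3,\R)$, with upper and lower unipotent subgroups $N$ and $\overline N$. Let $w_0$ be the antidiagonal matrix with entries $1,-1,1$. Suppose that $\gamma\in G$ and that
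\[
C_1=\gamma_{31},\qquad C_2=\gamma_{21}\gamma_{32}-\gamma_{22}\gamma_{31}
\]
are positive. Then $\gamma=nw_0tn'$, where $n,n'\in N$ and $t=\diag(C_1,C_2/C_1,1/C_2)$. Put
\[
\psi_1(n)=e(n_{12}+n_{23}),\qquad\psi_2(n)=e(n_{12}-n_{23}),\qquad\Psi(\gamma)=\psi_1(n)\psi_2(n').
\]
The next lemma is a form of the decomposition of K\i ral and Nakasuji \cite{KN}.

\begin{lemma}\label{lem:fine}
Let $\alpha\bar\alpha\equiv1\pmod g$. Consider the $\gamma\in N(\Z)\backslash SL(3,\Z)/N(\Z)$ with $(\gamma_{31},\gamma_{32})=g$, $\gamma_{33}\equiv\alpha\pmod g$, $C_1=gc_2$ and $C_2=gc_1$. The sum of $\Psi(\gamma)$ over them vanishes unless $c_1\equiv\alpha c_2\pmod g$. In that case it equals
\[
g\,S\Big(1,\frac{\bar\alpha c_1-c_2}g;c_1\Big)\,S\Big(1,\frac{c_1-\alpha c_2}g;c_2\Big).
\]
\end{lemma}
\begin{proof}
Let $\Gamma_P$ be the group of matrices in $SL(3,\Z)$ with last row $(0,0,1)$. Let $\gamma_0$ have the unimodular block $\left(\begin{smallmatrix}\bar\alpha&*\\g&\alpha\end{smallmatrix}\right)$ in the lower right corner. The matrices with given $g$ and $\alpha$ form the double coset $\Gamma_P\gamma_0\Gamma_P$. So our cosets are represented by products $\gamma_1\gamma_0\gamma_2$, with $\gamma_i=\left(\begin{smallmatrix}a_i&b_i\\c_i&d_i\end{smallmatrix}\right)\in SL(2,\Z)$ in the upper left corner. Such a product has $C_1=gc_2$ and $C_2=gc_1$.

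The solutions of $x\gamma_0=\gamma_0y$ with $x,y\in\Gamma_P$ differ from the identity only in the first row. That row is $(1,s,s')$ for $y$ and $(1,\alpha s-gs',*)$ for $x$, with $s,s'\in\Z$ arbitrary. Hence the cosets correspond bijectively to the pairs consisting of $a_2$ modulo $c_2$ and $d_1$ modulo $gc_1$, with $(a_2,c_2)=(d_1,c_1)=1$. Computing minors, we find that
\[
n_{12}=\frac{a_1}{c_1},\qquad n_{23}=\frac{c_1a_2+\bar\alpha d_1c_2}{gc_2},\qquad n_{12}'=\frac{d_2}{c_2},\qquad n_{23}'=\frac{\alpha c_1a_2+d_1c_2}{gc_1}.
\]
Therefore
\[
\Psi=e\Big(\frac{\overline{d_1}}{c_1}+\frac{d_1(\bar\alpha c_1-c_2)}{gc_1}+\frac{\overline{a_2}}{c_2}+\frac{a_2(c_1-\alpha c_2)}{gc_2}\Big).
\]
Summing first over $d_1$ and then over $a_2$ gives the result.
\end{proof}

Let $\Gamma_f$ be the group of $\gamma\in SL(3,\Z)$ with $df\mid\gamma_{31}$, $df\mid\gamma_{32}$ and $\gamma_{33}\equiv1\pmod d$. Let $\mathcal K_f(C_1,C_2)$ be the sum of $\Psi$ over the $N(\Z)$-double cosets in $\Gamma_f$ with the given $C_1,C_2$. By M\"obius inversion and the case $g=d$, $\alpha=1$ of Lemma \ref{lem:fine},
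\[
d\Sigma=\sum_{f\ge1}\mu(f)\Sigma_f,\qquad\Sigma_f=\sum_{C_1,C_2}\mathcal K_f(C_1,C_2)\,W\Big(\frac{C_2}{dT},\frac{C_1}{dT}\Big).
\]
For given $g,c_1,c_2$, at most $(c_2,g)$ classes $\alpha$ contribute in Lemma \ref{lem:fine}. So Weil's bound gives
\begin{equation}\label{eq:weil3}
\sum_{C_1,C_2\lesssim T}|\mathcal K_f(C_1,C_2)|\lesssim\sum_{df\mid g}g\,(T/g)^3\ll T^3f^{-2}.
\end{equation}
We may thus discard the $f$ that exceed a small power of $T$. It suffices to show that $\Sigma_f\lesssim T^{3-\delta}$ for $f\lesssim1$.

Let $a=\diag(T^{-1},1,T)$, and let $\pi$ be the right regular representation on $L^2(\Gamma_f\backslash G)$. Let $\mathcal H$ be its generic part. This is the orthogonal complement of the constants and of the Eisenstein series induced from characters of the maximal Levi subgroups.

\begin{lemma}\label{lem:decay}
For smooth $v_1,v_2\in\mathcal H$ we have $\langle\pi(aw_0)v_1,v_2\rangle\ll T^{-8/7}\mathcal S(v_1)\mathcal S(v_2)$. Here $\mathcal S$ is an $L^2$ Sobolev norm of fixed order, and the implied constant is absolute.
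\end{lemma}
\begin{proof}
By the spectral decomposition and \cite[Theorem 1]{BB}, every irreducible representation occurring in $\mathcal H$ is either tempered or a principal series whose exponents have real parts $(\sigma,0,-\sigma)$, with $\sigma\le\frac5{14}$. Its $SO(3)$-finite matrix coefficients lie in $L^p(G)$ for $p>2/(1-\sigma)$, and in particular in $L^{10/3}(G)$.

We now argue as in \cite{SW}. Let $F\in C_c(G)$. The spectral radius formula, H\"older's inequality and the Kunze--Stein inclusion $L^{7/5}*L^{10/7}\subset L^{10/7}$ of \cite{Co} bound the norm of $F$ in such a representation by
\[
\liminf_{n\to\infty}\|(F^**F)^{*n}\|_{10/7}^{1/(2n)}\ll\|F\|_{7/5}.
\]
This bound passes to $\mathcal H$. By duality, $\langle\pi(\cdot)v_1,v_2\rangle$ has $L^{7/2}$ norm $O(\|v_1\|\|v_2\|)$. In Cartan coordinates, Haar measure has density $\asymp T^4$ near $a$. The Sobolev inequality in these coordinates gives the lemma.
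\end{proof}

Let $\chi$ be a fixed smooth compactly supported probability density on $\overline N$. For $n\in N$, $\bar n\in\overline N$ and positive diagonal $s$, put
\[
F_i(ns\bar n)=\psi_i(n)\varphi_i(s)\chi(\bar n)\qquad(i=1,2),
\]
and put $F_i=0$ elsewhere. Here $\varphi_2$ is a smooth probability density supported within $\rho$ of the identity, where $T^{-1}\le\rho\le1$. The tame function $\varphi_1$ is defined by $\varphi_1(w_0taw_0)=W(C_2/dT,C_1/dT)$.

Consider the Poincar\'e series $\mathbf P_i(x)=\sum_{\gamma\in N(\Z)\backslash\Gamma_f}F_i(\gamma x)$. They satisfy $\mathcal S(\mathbf P_i)\lesssim\rho^{-O(1)}$. They lie in $\mathcal H$, because the characters $\psi_i$ are nondegenerate. Unfolding gives
\[
\langle\pi(aw_0)\mathbf P_1,\mathbf P_2\rangle=\sum_{\gamma\in N(\Z)\backslash\Gamma_f}\int_{N(\Z)\backslash G}F_1(\gamma xaw_0)\overline{F_2(x)}\,dx .
\]
If $x=ns\bar n$ lies in the support of $F_2$, then $xaw_0=nsaw_0\epsilon$, where $\epsilon=w_0a^{-1}\bar naw_0=1+O(T^{-1})$. By the support of $F_1$, only the $\gamma$ with $C_1,C_2>0$ contribute. Unfolding once more, we get
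\[
\langle\pi(aw_0)\mathbf P_1,\mathbf P_2\rangle=\sum_{C_1,C_2}\mathcal K_f(C_1,C_2)\int_GF_1(w_0txaw_0)\overline{F_2(x)}\,dx .
\]

In the last integral substitute $n=(sa)u(sa)^{-1}$. Haar measure becomes $T^{-4}\,du\,ds\,d\bar n$, and the argument of $F_1$ becomes $(w_0tsaw_0)(w_0uw_0)\epsilon$. On the support, $u$ is bounded, $n=1+\tO(T^{-1})$ and $C_1,C_2\lesssim T$. The integral is therefore
\[
T^{-4}\Big(W\Big(\frac{C_2}{dT},\frac{C_1}{dT}\Big)+\tO(\rho)\Big).
\]
By \eqref{eq:weil3} and Lemma \ref{lem:decay},
\[
\Sigma_f\lesssim\rho\,T^3+\rho^{-O(1)}T^{20/7}.
\]
We take $\rho$ to be a small negative power of $T$. This completes the proof of Proposition \ref{prop:kl}, and with it the proofs of Theorems \ref{thm:root} and \ref{thm:main}.

\section{Proof of Theorem \ref{thm:first}}
A smooth dyadic partition of unity gives $\cL(0)=\sum_{P\lesssim T^3}\cL_P$, up to a negligible error. For $P\le T^{3/2}$ we argue as in Section \ref{sec:off}, with $\kappa=1$ and $\mathcal B=1$. The diagonal is the term $l=m=1$. The proof of Lemma \ref{lem:short}, in which the bound for the sum over $n$ is now trivial, shows that the rest is $\tO(P)$. For $P>T^{3/2}$ we use \eqref{eq:dual} and Theorem \ref{thm:root}. For each parity we obtain
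\[
\int V\Big(\frac tT\Big)\cL(0)\dm=\frac1{\pi^2}\int V\Big(\frac tT\Big)t\,dt+\tO(T^{2-\delta}).
\]
The continuous spectrum contributes $\tO(T^{5/4})$, by \eqref{eq:gallagher}. Let $V$ approximate the indicator function of $[1,2]$, with transitions of width $\Lambda^{-1}$. By Cauchy's inequality and Theorem \ref{thm:main}, the transitions contribute $O(T^{2+\varepsilon}\Lambda^{-1/2})$. Summing over both parities and over dyadic intervals proves the theorem.

\end{document}
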